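\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\fe}{\mathfrak{f}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cv}{\mathsf{c}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\Zer}{\mathrm{Zer}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\dto}{\stackrel{d}{\to}}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks
\title{\bf Zeros of the partition functions for branching Brownian motion and super-Brownian motion}
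\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_t$ be a binary branching Brownian motion or a supercritical super-Brownian motion on $\R$, and let
$$Z_n(z)=\int_{\R}\e^{zx}X_n(\ud x)$$
be its partition function at the complex inverse temperature $z$. We show that the zeros of $Z_n$ obey the same global law as those of the random energy model.

Our main goal is their local structure. For branching Brownian motion we describe the zeros near every point of the complex plane, including all phase boundaries. Depending on the point, the limit is the zero set of one of four Gaussian analytic functions, the zero set of the martingale limit or of the Laplace transform of the extremal process, a randomly shifted lattice, or a deterministic set. We also prove that, near the circular part of the boundary of its domain, the zeros of the limit of the complex additive martingale converge to the determinantal Bergman process, and that this limit cannot be continued analytically beyond its domain. The results on the high temperature phase, the fluctuation phase and their common boundary hold for super-Brownian motion as well.
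\end{abstract}

\section{Introduction}\label{sec1}

Since the work of Yang and Lee \cite{YL} and Fisher \cite{Fi}, phase transitions have been studied through the complex zeros of the partition function. In a disordered system these zeros are random, and they are understood in few models. The basic solved case is the random energy model (REM), whose energies are independent. Derrida \cite{De} predicted that its zeros fill two-dimensional regions and also line up along curves. Kabluchko and Klimovsky \cite{KK} proved this and found the local limits, and in \cite{KK2} they treated hierarchical models with finitely many levels.

In this paper we take up the same problem for the directed polymer on a tree of Derrida and Spohn \cite{DS}. Its energies are the positions of a branching Brownian motion (BBM), and are correlated at all scales. We also treat the measure-valued version of this model, the super-Brownian motion (SBM). Writing $X_t$ for either process, we ask where the zeros of the entire function $Z_n(z)=\langle \e^{z\cdot},X_n\rangle$ lie, and what they look like under magnification.

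Earlier work concerns the values of $Z_n$ rather than its zeros. Derrida, Evans and Speer \cite{DES} found three phases for tree polymers with complex weights. In the high temperature phase, Biggins \cite{Big} proved that $W_n(z)=Z_n(z)/\E Z_n(z)$ converges locally uniformly to an analytic function $W_\infty$. Convergence on the boundary of this phase was studied in \cite{KM}, and the fluctuations of $W_n(z)-W_\infty(z)$ in \cite{IKM}. A Gaussian analytic function describes these fluctuations near $z=0$, see \cite{GK}. For BBM, the glassy phase was studied in \cite{MRV,HK1}, and Hartung and Klimovsky \cite{HK2} obtained the free energy in all phases, with limit laws for $Z_n(z)$ at a fixed $z$. The neighbourhood of the real critical point is the subject of \cite{Ma1,Pa} and of the recent paper \cite{CP}. As far as we know, the local structure of the zeros has remained open outside the high temperature phase, as has the question whether $W_\infty$ extends beyond that phase.

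The analysis of the REM rests on the fact that its partition function is a sum of independent, identically distributed terms. This fails for BBM, and SBM has no particles at all. We use instead the method that T.~Yang \cite{Y} introduced for the fluctuations of superprocesses. Given the present state, the characteristic exponent of the next increment has a L\'evy-Khintchine form and is a linear functional of that state. A law of large numbers identifies this functional, and the Markov property allows an induction over time. We apply this scheme to random analytic functions, over an unbounded number of time steps. The linear functional that arises is again a partition function, evaluated at $z+\bar w$. Thus the zeros near $z_0$ are governed by the model at the real inverse temperature $2\,\re z_0$.

Our main theorems give the following picture.
\begin{itemize}
\item At the macroscopic scale the zeros are distributed as in the REM (Theorem \ref{thm1}).
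\item In the fluctuation phase, and on its boundary, they converge locally to the zeros of Gaussian analytic functions. In the glassy phase they converge without rescaling. Between the glassy and the high temperature phases they form a lattice (Theorems \ref{thm2} and \ref{thm3}).
\item The zeros of $W_\infty$ accumulate on two circular arcs, where they are asymptotically determinantal. For BBM, the boundary of the high temperature phase is a natural boundary for $W_\infty$ (Theorem \ref{thm4}).
\end{itemize}

The rest of Section \ref{sec1} defines the models and states the results. Section \ref{sec2} contains the L\'evy-Khintchine representation, a criterion for convergence to a Gaussian analytic function, and the law of large numbers. Theorem \ref{thm2} is proved in Section \ref{sec3}, Theorem \ref{thm1} in Section \ref{sec4}, Theorem \ref{thm3} in Section \ref{sec5}, and Theorem \ref{thm4} in Section \ref{sec6}. Two lemmas on concentration are collected in the Appendix.

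\textbf{Notation:} We write $z=\sigma+i\tau$, $z_0=\sigma_0+i\tau_0$ and $\langle f,\mu\rangle:=\int f\,\ud\mu$. The positive constants $c,C$ may change from line to line, and $n,k$ are integers. For a domain $U$, $\mathcal H(U)$ is the space of analytic functions on $U$ with the topology of locally uniform convergence. For $F\not\equiv0$, $\Zer(F)$ is the counting measure of the zeros of $F$, with multiplicities. Measures converge in the vague topology. We denote by $G[K]$ the centred Gaussian analytic function with $\E\, G(\zeta)\overline{G(\eta)}=K(\zeta,\eta)$ and $\E\, G(\zeta)G(\eta)=0$. Finally, $B$ is a standard real Brownian motion, started from $x$ under $\Pi_x$, and $T$ is its hitting time of $0$.

\subsection{The branching models}

We consider two processes, both started from $X_0=\delta_0$, with natural filtration $(\F_t)$.

\textbf{(B)} Particles move as standard Brownian motions and split into two at rate $1$. We let $\mathcal N_t$ be the set of particles at time $t$ and $X_t=\sum_{u\in\mathcal N_t}\delta_{x_u(t)}$. We set $\chi:=1$ and $\varrho:=2$.

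\textbf{(S)} $X$ is the superprocess with standard Brownian motion as spatial motion and branching mechanism
$$\psi(\theta)=-\theta+b\theta^2+\int_{(0,\infty)}(\e^{-\theta r}-1+\theta r)\,\pi(\ud r),$$
see \cite{Li}. We set $\chi:=0$ and $\varrho:=2b+\int r^2\pi(\ud r)$.

\begin{assumption}\label{as}
In case (S), $\varrho<\infty$ and Grey's condition holds: $\psi(\theta)>0$ for large $\theta$ and $\int^\infty\ud\theta/\psi(\theta)<\infty$.
\end{assumption}

This assumption is in force throughout. In case (S) it implies $\pp(X_1=0)>0$. In both cases the survival event $\mathcal S:=\{X_t\ne0\ \forall t\}$ has positive probability, and $\langle1,X_n\rangle\to\infty$ a.s.\ on $\mathcal S$. We put $\pp^*:=\pp(\cdot\,|\,\mathcal S)$. With $T_tf(x):=\e^t\,\Pi_x[f(B_t)]$, the standard moment formulas read $\E\langle f,X_t\rangle=T_tf(0)$ and
\begin{equation}\label{var}
\mathrm{Var}\langle f,X_t\rangle=\varrho\int_0^tT_s\big((T_{t-s}f)^2\big)(0)\,\ud s+\chi\big(T_t(f^2)(0)-(T_tf(0))^2\big).
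\end{equation}
In particular $Z_t(z):=\langle \e^{z\cdot},X_t\rangle$ is a.s.\ entire, and
$$W_t(z):=\e^{-m(z)t}Z_t(z),\qquad m(z):=1+z^2/2,$$
is a martingale of mean one for each $z$.

\subsection{Phase diagram and main results}

The glassy phase and the fluctuation phase are, respectively,
$$\D_2:=\{|\sigma|>1/\sqrt2,\ |\sigma|+|\tau|>\sqrt2\},\qquad \D_3:=\{|\sigma|<1/\sqrt2,\ |z|>1\}.$$
The high temperature phase $\D_1$ is the complement of $\overline{\D_2\cup\D_3}$. It is the interior of the convex hull of the unit disc and $\pm\sqrt2$. The rest of the plane consists of
\begin{itemize}
\item the \emph{arcs} $\{|z|=1,\ |\sigma|<1/\sqrt2\}$,
\item the \emph{segments} $\{|\sigma|+|\tau|=\sqrt2,\ 1/\sqrt2<|\sigma|<\sqrt2\}$,
\item the \emph{half-lines} $\{|\sigma|=1/\sqrt2,\ |\tau|>1/\sqrt2\}$,
\item the \emph{triple points} $(\pm1\pm i)/\sqrt2$ and the \emph{critical points} $\pm\sqrt2$.
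\end{itemize}
Let $\fe$ be the continuous function equal to $\re m(z)$ on $\D_1$, to $\sqrt2|\sigma|$ on $\D_2$, and to $\frac12+\sigma^2$ on $\D_3$. On $\D_1$, $W_n$ converges a.s.\ to an analytic function $W_\infty$ (Proposition \ref{lln}).

\begin{theorem}[Global law]\label{thm1}
For (B) and (S), in $\pp^*$-probability, $n^{-1}\log|Z_n|\to\fe$ in $L^1_{\rm loc}(\C)$ and $n^{-1}\Zer(Z_n)\to\frac1{2\pi}\nabla^2\fe$. The limit measure has area density $1/\pi$ on $\D_3$, linear density $1/(2\pi)$ on the arcs, linear density $|\tau|/(\sqrt2\pi)$ on the segments, and no other mass.
\end{theorem}

\begin{theorem}\label{thm2}
For (B) and (S), the following hold under $\pp^*$.
\begin{description}
\item{(i)} $\Zer(Z_n)\to\Zer(W_\infty)$ on $\D_1$, almost surely.
\item{(ii)} If $z_0\in\D_3$ and $z_n(\zeta)=z_0+\zeta/\sqrt n$, then $\Zer(Z_n\circ z_n)\dto\Zer\big(G[\e^{\zeta\bar\eta}]\big)$.
\item{(iii)} If $z_0$ lies on an arc and $z_n(\zeta)=z_0\e^{\zeta/n}$, then $\Zer(Z_n\circ z_n)\dto\Zer\big(G[\int_0^1\e^{(\zeta+\bar\eta)s}\ud s]\big)$.
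\end{description}
\end{theorem}

We turn to the closure of $\D_2$. By the symmetry $x\mapsto-x$ it is enough to consider $\sigma>0$. Put $\D_2^+:=\D_2\cap\{\sigma>0\}$ and
$$q(z):=m(z)-\sqrt2z=\tfrac12(z-\sqrt2)^2,\qquad \Psi(\zeta):=\int_0^\infty y\,\e^{-\zeta y-y^2/2}\ud y .$$
Let $\mathcal E$ be the limit in law of the extremal process $\mathcal E_n:=\sum_{u\in\mathcal N_n}\delta_{x_u(n)-a_n}$ of BBM, where $a_n:=\sqrt2n-\frac3{2\sqrt2}\log n$, see \cite{ABBS,ABK}.

\begin{theorem}\label{thm3}
For (B), the following hold.
\begin{description}
\item{(i)} The function $z\mapsto\langle \e^{z\cdot},\mathcal E\rangle$, $\sigma>\sqrt2$, has a.s.\ an analytic continuation $F$ to $\D_2^+$. We have $\e^{-a_nz}Z_n(z)\dto F$ in $\mathcal H(\D_2^+)$, and $\Zer(Z_n)\dto\Zer(F)$ on $\D_2^+$.
\item{(ii)} If $z_n(\zeta)=\sqrt2+\zeta/\sqrt n$, then $\Zer(Z_n\circ z_n)\to\Zer(\Psi)$ in probability.
\item{(iii)} If $z_0$ lies on a half-line, $\sigma_0>0$ and $z_n(\zeta)=z_0+\zeta/\sqrt n$, then $\Zer(Z_n\circ z_n)\dto\Zer\big(G[\Psi(\zeta+\bar\eta)]\big)$.
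\item{(iv)} If $z_0=(1\pm i)/\sqrt2$ and $z_n(\zeta)=z_0\e^{\zeta/n}$, then $\Zer(Z_n\circ z_n)\dto\Zer\big(G[\int_0^1\e^{(\zeta+\bar\eta)s}s^{-1/2}\ud s]\big)$.
\item{(v)} Let $z_0$ lie on a segment, with $\sigma_0>0$. Let $z_n(\zeta)$ be the solution near $z_0$ of
\begin{equation}\label{zn}
q(z_n(\zeta))=q(z_0)-\frac{h_n+\zeta}{n},\qquad h_n:=\frac{\sigma_0}{\sqrt2}\log\big(\sqrt n\log n\big).
\end{equation}
There is a tight sequence of complex random variables $\zeta_n^*$ such that, for every continuous $g$ with compact support,
$$\langle g,\Zer(Z_n\circ z_n)\rangle-\sum_{j\in\mathbb Z}g(\zeta_n^*+2\pi ij)\to0\quad\mbox{in probability.}$$
\end{description}
\end{theorem}

Our last result concerns the martingale limit itself.

\begin{theorem}\label{thm4}
\begin{description}
\item{(i)} For (B) and (S), let $z_0$ lie on an arc. Under $\pp^*$, as $\varepsilon\downarrow0$, the zeros of $\zeta\mapsto W_\infty(z_0\e^{-\varepsilon\zeta})$ in $\{\re\zeta>0\}$ converge in law to the determinantal point process with kernel $\pi^{-1}(\zeta+\bar\eta)^{-2}$ with respect to area. Moreover, $\pp^*$-a.s., every point of the arcs is an accumulation point of zeros of $W_\infty$.
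\item{(ii)} For (B), almost surely, $W_\infty$ has no analytic continuation to a neighbourhood of any point of $\partial\D_1$.
\end{description}
\end{theorem}

\begin{remark}
(i) Theorems \ref{thm2} and \ref{thm3} cover every point of $\C$ for BBM. The global law and Theorem \ref{thm2}(ii) agree with the REM. Other features do not. In the REM a compact subset of $\D_1$ is free of zeros with high probability, and the zeros along the arcs are equally spaced \cite{KK}. Here $W_\infty$ has infinitely many zeros, and along the arcs we find the limit known for Kac polynomials near the unit circle, see \cite{Sh}.

\noindent(ii) For BBM, some of the statements are short steps from known results: Theorem \ref{thm1} from \cite{HK2}, Theorem \ref{thm2}(i) from \cite{Big}, and Theorem \ref{thm3}(ii) from \cite{Pa}. Limit laws at a single point $z$, corresponding to Theorem \ref{thm2}(ii),(iii) and Theorem \ref{thm3}(i),(iii),(iv), are found in \cite{HK1,HK2}.

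\noindent(iii) We do not identify the limit law of $\zeta_n^*$, and we do not prove Theorems \ref{thm3} and \ref{thm4}(ii) for SBM.
\end{remark}

\section{Preliminaries}\label{sec2}

\subsection{A L\'evy-Khintchine representation}

In case (S), $X_1$ is an infinitely divisible random measure, and we let $\LL$ be its L\'evy measure, see \cite[Chapters 1 and 2]{Li}. Since $\pp(X_1=0)>0$, there is no deterministic part and $\LL$ is finite. In case (B), let $\LL$ be the law of $X_1$. By the Markov property and translation invariance, given $\F_k$,
\begin{equation}\label{cluster}
\langle f,X_{k+1}\rangle=\sum_j\langle f(x_j+\cdot),\nu_j\rangle .
\end{equation}
In case (S), the $(x_j,\nu_j)$ form a Poisson process with intensity $X_k\otimes\LL$. In case (B), the $x_j$ are the atoms of $X_k$ and the $\nu_j$ are independent with law $\LL$. Define
$$\Delta_k(z):=W_{k+1}(z)-W_k(z),\qquad \xi_\nu(z):=\e^{-m(z)}\langle \e^{z\cdot},\nu\rangle-\chi .$$
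By \eqref{var}, the supremum $\xi^*_\nu$ of $|\xi_\nu|$ over any fixed compact set belongs to $L^2(\LL)$. In case (B) it has moments of all orders, because $\#\mathcal N_1$ is geometric and independent of the motions. Since $m(z+w)-m(z)-m(w)=zw-1$, \eqref{var} also gives
\begin{equation}\label{cov}
\E[W_t(z)W_t(w)]-1=\big(\varrho+\chi(zw-1)\big)\int_0^t\e^{(zw-1)s}\ud s .
\end{equation}
Let $\cv(z,w)$ be the value of \eqref{cov} at $t=1$. Then $\cv(z,w)=\int\xi_\nu(z)\xi_\nu(w)\LL(\ud\nu)$, $\cv(z,\bar z)>0$, and by \eqref{cluster},
\begin{equation}\label{ccov}
\E[\Delta_k(z)\Delta_k(w)\,|\,\F_k]=\cv(z,w)\,\e^{(zw-1)k}\,W_k(z+w).
\end{equation}
Put $\phi(y):=|y|^2(1\wedge|y|)$.

\begin{lemma}\label{LK}
Let $Y=\re\sum_jc_j\Delta_k(z_j)$ be a finite sum with $c_j,z_j\in\C$, and let $y(x,\nu):=\re\sum_jc_j\e^{z_jx-m(z_j)k}\xi_\nu(z_j)$. Write $\iint$ for the integral with respect to $X_k\otimes\LL$, and let $Q:=\E[Y^2|\F_k]=\iint y^2$. Then, for $1<r\le2$,
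$$\E[|Y|^r|\F_k]\le C_r\iint|y|^r,\qquad \big|\E[\e^{iY}|\F_k]-\e^{-Q/2}\big|\le4\iint\phi(y).$$
\end{lemma}

\begin{proof}
Let $\Phi(x):=\int(\e^{iy}-1-iy)\LL(\ud\nu)$. By \eqref{cluster},
$$\E[\e^{iY}|\F_k]=\exp\langle\Phi,X_k\rangle\ \mbox{ in case (S)},\qquad \E[\e^{iY}|\F_k]=\prod_{u\in\mathcal N_k}(1+\Phi(x_u(k)))\ \mbox{ in case (B)}.$$
We use that $|\e^a-\e^{a'}|\le|a-a'|$ when $\re a,\re a'\le0$, and that $|\prod a_j-\prod a'_j|\le\sum|a_j-a_j'|$ for numbers in the closed unit disc. Applied to $\theta Y$, these give $|1-\E[\e^{i\theta Y}|\F_k]|\le2\iint(|\theta y|\wedge|\theta y|^2)$. For $r<2$, the first claim follows on integrating against $\theta^{-1-r}\ud\theta$, because $|Y|^r=c_r\int_0^\infty(1-\cos\theta Y)\theta^{-1-r}\ud\theta$. For $r=2$ it is an identity.

Let $v(x):=\int y^2\LL(\ud\nu)$. Then $|\Phi+v/2|\le\int\phi(y)\ud\LL$, which proves the second claim in case (S). In case (B) there is the additional error $|\e^{-v/2}-1+v/2|\le\phi(\sqrt v)$ for each particle. As $\LL$ is then a probability measure, $v\le2\int y^21_{\{y^2>v/2\}}\ud\LL$. Hence $\phi(\sqrt v)\le2\sqrt2\int\phi(y)\ud\LL$.
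\end{proof}

\subsection{Convergence of random analytic functions}

We use two standard facts, see \cite{KK,Sh}. By Montel's theorem, a sequence in $\mathcal H(U)$ is tight if its suprema over compact sets are tight. By Hurwitz's theorem, $F_n\dto F$ in $\mathcal H(U)$ with $F\not\equiv0$ a.s.\ implies $\Zer(F_n)\dto\Zer(F)$. Suprema will be estimated by the following form of Lenglart's inequality.

\begin{lemma}\label{leng}
Let $d_k$ be finitely many square integrable martingale differences, with $d_k$ measurable for $\F_{k+1}$, which are analytic on a disc $U$. Let $\Gamma$ be the average over $\zeta\in U$ of $\sum_k\E[|d_k(\zeta)|^2|\F_k]$, and let $U'$ be the concentric disc of half the radius. Then, for $a,a'>0$,
$$\pp\Big(\sup_{U'}\Big|\sum_kd_k\Big|>a\Big)\le\frac{4a'}{a^2}+\pp(\Gamma>a').$$
\end{lemma}

\begin{proof}
Stop the sum just before the partial sums of $\Gamma$ exceed $a'$, and call the result $M$. The average of $|M|^2$ over $U$ has expectation at most $a'$. By subharmonicity, $\sup_{U'}|M|^2$ is at most four times this average.
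\end{proof}

The next proposition is our version of the induction in \cite{Y}. Its proof uses the stopping argument of the martingale central limit theorem \cite{HH}.

\begin{proposition}\label{crit}
Let $(F_n)$ be tight in $\mathcal H(U)$, and let $r_n\to\infty$. Suppose that $F_n(\zeta)-\sum_{r_n\le k<t_n}d_k(\zeta)\to0$ in probability for each $\zeta$, where $d_k(\zeta)=g_{n,k}(\zeta)\Delta_k(z_n(\zeta))$ with deterministic $g_{n,k}$ and $z_n$. Let $K$ be the covariance kernel of a Gaussian analytic function $G[K]\not\equiv0$, and let $W\ge0$ be a finite random variable which is positive a.s.\ on $\mathcal S$. Suppose that for all $\zeta,\eta\in U$, in probability, with $z=z_n(\zeta)$,
\begin{description}
\item{(a)} $\sum_k\E[d_k(\zeta)\overline{d_k(\eta)}|\F_k]\to W K(\zeta,\eta)$;
\item{(b)} $\sum_k\E[d_k(\zeta)d_k(\eta)|\F_k]\to0$;
\item{(c)} $\sum_k\iint\phi\big(g_{n,k}(\zeta)\e^{zx-m(z)k}\xi_\nu(z)\big)X_k(\ud x)\LL(\ud\nu)\to0$.
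\end{description}
Then, under $\pp^*$, $F_n\dto\sqrt W\,G[K]$ with $G[K]$ independent of $W$, and $\Zer(F_n)\dto\Zer(G[K])$.
\end{proposition}

\begin{proof}
Fix finitely many $\theta_j\in\C$ and $\zeta_j\in U$. Put $Y_k:=\re\sum_j\theta_jd_k(\zeta_j)$, $Q_k:=\E[Y_k^2|\F_k]$ and $e_k:=|\E[\e^{iY_k}|\F_k]-\e^{-Q_k/2}|$. By (a) and (b),
$$\sum_kQ_k\to Q:=\tfrac12W\sum_{j,l}\theta_j\bar\theta_lK(\zeta_j,\zeta_l)\quad\mbox{in probability}.$$
Since $\phi(a+a')\le8(\phi(a)+\phi(a'))$, Lemma \ref{LK} and (c) give $\sum_ke_k\to0$ in probability.

Fix $R>0$. Let $\rho$ be the first $k\ge r_n$ with $\sum_{j\le k}Q_j>R$ or $\sum_{j\le k}e_j>1$, and $\rho=t_n$ if there is none. Put $M_k:=\exp\sum_{r_n\le j<k\wedge\rho}(iY_j+Q_j/2)$. Since $\{k<\rho\}\in\F_k$,
$$\big|\E[M_{k+1}-M_k|\F_k]\big|\le \e^{R/2}e_k1_{\{k<\rho\}} .$$
Summing over $k$, we get $\E[HM_{t_n}]\to\E H$ for every bounded $H$ that is measurable for some $\F_r$. As $|M_{t_n}|\le \e^{R/2}$, this extends to every bounded $\F_\infty$-measurable $H$. Take $H=H'\e^{-Q/2}1_{\{Q<R\}}$. On $\{Q<R\}$ we have $\e^{-Q/2}M_{t_n}-\e^{i\sum Y_k}\to0$ in probability. Letting $R\to\infty$ gives $\E[H'\e^{i\sum Y_k}]\to\E[H'\e^{-Q/2}]$. The choice $H'=1_{\mathcal S}$ yields finite dimensional convergence under $\pp^*$. Tightness and Hurwitz's theorem complete the proof.
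\end{proof}

\subsection{First order behaviour of the partition function}

By Lemma \ref{LK}, for $1<r\le2$ and locally uniformly in $z$,
\begin{align}
\|\Delta_k(z)\|_r&\le C\exp\{k\,(m(r\sigma)/r-\re m(z))\},\label{Lr1}\\
\|Z_n(z)\|_r&\le C(n+1)\exp\{n\max(\re m(z),\,m(r\sigma)/r)\}.\label{Lr2}
\end{align}
The second bound follows from the first by summation. For $0<r\le1$, \eqref{cluster}, the subadditivity of $a\mapsto a^r$ and the finiteness of $\LL$ give
\begin{equation}\label{Lr3}
\E|Z_n(z)|^r\le\E Z_n(\sigma)^r\le C\,\E Z_{n-1}(r\sigma)\le C\e^{m(r\sigma)n}.
\end{equation}
For $|\sigma|<\sqrt2$, the minimum of $m(r\sigma)/r$ over $r\in(1,2]$ equals $\frac12+\sigma^2$ if $|\sigma|\le1/\sqrt2$, and $\sqrt2|\sigma|$ otherwise. It is smaller than $\re m(z)$ exactly when $z\in\D_1$, and
\begin{equation}\label{fmax}
\fe(z)=\min_{1<r\le2}\max(\re m(z),\,m(r\sigma)/r)\qquad\mbox{for }|\sigma|<\sqrt2 .
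\end{equation}
The following result is due to Biggins \cite{Big} in case (B), and his proof carries over.

\begin{proposition}[Law of large numbers]\label{lln}
$W_n\to W_\infty$ locally uniformly on $\D_1$, a.s.\ and in $L^1$. For each real $\sigma\in(-\sqrt2,\sqrt2)$, $W_\infty(\sigma)>0$ a.s.\ on $\mathcal S$.
\end{proposition}

\begin{proof}
Each point of $\D_1$ is the centre of a disc on which, for a suitable $r$, \eqref{Lr1} gives $\E|\Delta_k(z)|\le C\e^{-ck}$. By the mean value property, $\sum_k\E\sup|\Delta_k|<\infty$ on a smaller disc. This proves convergence, and $\E W_\infty(\sigma)=1$. Hence $p:=\pp(W_\infty(\sigma)=0)<1$. The branching property and translation invariance give $\pp(W_\infty(\sigma)=0|\F_n)=p^{\langle1,X_n\rangle}$, which tends to $0$ on $\mathcal S$. We conclude by L\'evy's zero-one law.
\end{proof}

\section{Gaussian zeros in the strip $|\sigma|<1/\sqrt2$}\label{sec3}

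In this strip, convergence of the covariance \eqref{cov} is enough to identify the zeros.

\begin{proposition}\label{gauss}
Let $|\sigma_0|<1/\sqrt2$, $\tau_0\ne0$ and $t_n\to\infty$. Let $z_n,N_n\in\mathcal H(U)$ satisfy $z_n\to z_0$ and $|N_n|\to\infty$ locally uniformly. Suppose that, locally uniformly,
$$\frac{\E\big[W_{t_n}(z_n(\zeta))\overline{W_{t_n}(z_n(\eta))}\big]}{N_n(\zeta)\overline{N_n(\eta)}}\to K(\zeta,\eta),\qquad\mbox{with } K(\zeta,\zeta)>0 .$$
Then $F_n:=(W_{t_n}\circ z_n)/N_n$ satisfies the conclusion of Proposition \ref{crit} with $W=W_\infty(2\sigma_0)$.
\end{proposition}

\begin{proof}
Since $\E|F_n(\zeta)|^2$ is locally bounded, $(F_n)$ is tight. Write $z=z_n(\zeta)$, $w=z_n(\eta)$ and $d_k(\zeta):=\Delta_k(z)/N_n(\zeta)$. Let $r_n\to\infty$ so slowly that $r_n<t_n$ and $W_{r_n}(z)/N_n(\zeta)\to0$ in $L^2$ for all $\zeta$. Put
$$v_k(\zeta):=|N_n(\zeta)|^{-2}\e^{(|z|^2-1)k}=|N_n(\zeta)|^{-2}\e^{(m(2\sigma)-2\re m(z))k}.$$
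By \eqref{ccov}, $\E|d_k(\zeta)|^2=\cv(z,\bar z)v_k(\zeta)$, so that $\sum_{k<t_n}v_k(\zeta)\le C$. We check the three conditions of Proposition \ref{crit}.

(a) By \eqref{ccov}, the sum in question is
$$\sum_{r_n\le k<t_n}\frac{\cv(z,\bar w)\,\e^{(z\bar w-1)k}}{N_n(\zeta)\overline{N_n(\eta)}}\;W_k(z+\bar w).$$
The deterministic coefficients are bounded by $C(v_k(\zeta)v_k(\eta))^{1/2}$, and their sum tends to $K(\zeta,\eta)$. Since $z+\bar w\to2\sigma_0\in\D_1$, Proposition \ref{lln} gives $\sup_{k\ge r_n}|W_k(z+\bar w)-W_\infty(2\sigma_0)|\to0$ a.s. This proves (a).

(b) We have $\re m(2z_0)<m(2\sigma_0)$ because $\tau_0\ne0$. Also $m(2r\sigma_0)/r<m(2\sigma_0)$ for $r>1$ close to $1$, because $|2\sigma_0|<\sqrt2$. By \eqref{Lr2} there is $c>0$ with $\E|Z_k(z+w)|\le C\e^{(m(2\sigma_0)-2c)k}$ for all $k$ and all large $n$. Hence, by \eqref{ccov},
$$\E\big|\E[d_k(\zeta)d_k(\eta)|\F_k]\big|\le C(v_k(\zeta)v_k(\eta))^{1/2}\e^{-ck},$$
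and the sum over $k\ge r_n$ tends to $0$.

(c) The argument of $\phi$ has modulus at most $(v_k\,\e^{2\sigma x-m(2\sigma)k})^{1/2}\xi_\nu^*$. By the first moment formula and a Gaussian change of measure, $\E\langle \e^{2\sigma\cdot-m(2\sigma)k}f,X_k\rangle=\Pi_0[f(B_k+2\sigma k)]$. So the $k$-th term of (c) has expectation at most
$$v_k(\zeta)\;\Pi_0\int(\xi_\nu^*)^2\Big(1\wedge C\xi^*_\nu\,\e^{\sigma B_k-(1/2-\sigma^2)k}\Big)\LL(\ud\nu).$$
As $\sigma_0^2<1/2$, the second factor tends to $0$ as $k\to\infty$, uniformly for $\sigma$ near $\sigma_0$, by dominated convergence. Thus (c) holds.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm2}:} Part (i) follows from Proposition \ref{lln} and Hurwitz's theorem. For (ii) and (iii) we apply Proposition \ref{gauss} with $t_n=n$, noting that $\tau_0\ne0$ and that $Z_n$ and $W_n$ have the same zeros. In (ii),
$$n(z\bar w-1)=n(|z_0|^2-1)+\sqrt n(\bar z_0\zeta+z_0\bar\eta)+\zeta\bar\eta .$$
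Take $N_n(\zeta)=\exp\{n(|z_0|^2-1)/2+\sqrt n\,\bar z_0\zeta\}$. By \eqref{cov}, $K(\zeta,\eta)=(\chi+\varrho/(|z_0|^2-1))\,\e^{\zeta\bar\eta}$. In (iii), $z\bar w=\e^{(\zeta+\bar\eta)/n}$. With $N_n=\sqrt n$ we get $K(\zeta,\eta)=\varrho\int_0^1\e^{(\zeta+\bar\eta)s}\ud s$. Constant factors do not affect the zeros.\qed

\section{The global law}\label{sec4}

\noindent\textbf{Proof of Theorem \ref{thm1}:} On $\mathcal S$, the function $u_n:=n^{-1}\log|Z_n|$ is subharmonic and $\nabla^2u_n=2\pi n^{-1}\Zer(Z_n)$.

\smallskip
\noindent{\it Step 1: Upper bound.} Fix $z_0$ and $\varepsilon>0$. There are $r>0$ and a disc around $z_0$ on which $\E|Z_n(z)|^r\le C\e^{rn(\fe(z_0)+\varepsilon)}$. For $|\sigma_0|<\sqrt2$ this follows from \eqref{Lr2} and \eqref{fmax}. For $|\sigma_0|\ge\sqrt2$ it follows from \eqref{Lr3} with $r=\sqrt2/|\sigma_0|$. Since $|Z_n|^r$ is subharmonic, the same bound holds for the supremum over a smaller disc. By the Borel-Cantelli lemma and a covering argument, a.s.\ $\limsup_n\sup_{\mathcal K}(u_n-\fe)\le0$ for every compact $\mathcal K$.

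\smallskip
\noindent{\it Step 2: Lower bound at points.} By Proposition \ref{lln}, $\pp^*$-a.s., $u_n\to\fe$ at every point of $\D_1$ which is not a zero of $W_\infty$. As $u_n$ is convex on $\R$, $m(\sqrt2)=2$ and $m'(\sqrt2)=\sqrt2$, it follows that $\liminf u_n(\sigma)\ge\sqrt2|\sigma|$ for real $|\sigma|>\sqrt2$. For $z_0\in\D_3$, the proof of Theorem \ref{thm2}(ii) shows that $W_n(z_0)/N_n(0)$ converges in $\pp^*$-law to an a.s.\ nonzero limit. Hence $u_n(z_0)\to\re m(z_0)+(|z_0|^2-1)/2=\fe(z_0)$ in $\pp^*$-probability.

\smallskip
\noindent{\it Step 3: Identification.} From any subsequence we can extract a further one along which, $\pp^*$-a.s., $u_n\to\fe$ on a countable dense subset of $\D_3$. Fix a sample point where this and the a.s.\ statements above hold. By \cite[Theorem 4.1.9]{Ho}, a sequence of subharmonic functions which is locally bounded above, and has no subsequence tending to $-\infty$, is relatively compact in $L^1_{\rm loc}$. Moreover each limit point $u$ is subharmonic, and $u\ge\limsup u_n$ everywhere along the corresponding subsequence.

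By Step 1, $u\le\fe$. By Step 2 and upper semicontinuity, $u=\fe$ on $\D_1\cup\D_3$ and at the real points of $\D_2$. On each of the two components of $\D_2$, $\fe$ is harmonic. So $u-\fe$ is subharmonic there and attains its maximum $0$, and hence vanishes. Thus $u=\fe$ a.e., which proves both convergences.

Finally, $\nabla^2\fe=2$ on $\D_3$, and $\nabla^2\fe=0$ on $\D_1\cup\D_2$. The jump of the normal derivative of $\fe$ is $1$ on the arcs, $\sqrt2|\tau|$ on the segments and $0$ on the half-lines. This gives the stated densities.\qed

\section{The glassy phase and its boundary}\label{sec5}

In this section $X$ is the BBM. Put $V_u(t):=\sqrt2t-x_u(t)$ and
$$\hZ_k(z):=\sum_{u\in\mathcal N_k}\e^{-zV_u(k)}=\e^{q(z)k}W_k(z),\qquad \hD_k(z):=\e^{q(z)k}\Delta_k(z).$$
Then, using \eqref{ccov},
\begin{equation}\label{hat}
\hZ_n(z)=\e^{q(z)n}+\sum_{k<n}\e^{q(z)(n-k)}\hD_k(z),\qquad \E[\hD_k(z)\hD_k(w)|\F_k]=\cv(z,w)\hZ_k(z+w).
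\end{equation}

\subsection{Estimates at real temperatures}

We use the following two known results.
\begin{description}
\item{(F1)} (\cite{AS,Ma1} and \cite[Theorem 1.1]{Pa}.) There is a random variable $D\in(0,\infty)$, a constant multiple of the limit of the derivative martingale, such that for every real $w$, $\sqrt n\,\hZ_n(\sqrt2+w/\sqrt n)\to D\,\Psi(w)$ in probability.
\item{(F2)} (\cite{ABBS,ABK,Ma2}.) $\mathcal E_n\dto\mathcal E$, and $\mathcal E$ has infinitely many atoms a.s. For each $\gamma>\sqrt2$, the sequence $\langle \e^{\gamma\cdot},\mathcal E_n\rangle$ is tight.
\end{description}
The left side of (F1) is the Laplace transform of the measure $\sqrt n\sum_u\e^{-\sqrt2V_u(n)}\delta_{V_u(n)/\sqrt n}$. Pass to subsequences along which (F1) holds a.s.\ at all rational $w$. Vitali's theorem and the continuity theorem then show that, in probability,
\begin{gather}
\sqrt n\,\hZ_n(\sqrt2+w/\sqrt n)\to D\,\Psi(w)\quad\mbox{locally uniformly in }w\in\C,\label{F1c}\\
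\sqrt n\sum_{u\in\mathcal N_n}\e^{-\sqrt2V_u(n)}1_{\{\sqrt n\le V_u(n)\le2\sqrt n\}}\to(\e^{-1/2}-\e^{-2})D.\label{F1m}
\end{gather}
By (F2), for each $\varepsilon>0$,
\begin{equation}\label{many}
\#\{u\in\mathcal N_n:V_u(n)\le\varepsilon n\}\to\infty\quad\mbox{in probability}.
\end{equation}

The many-to-one formula and Girsanov's theorem give, for nonnegative $f$,
\begin{equation}\label{m21}
\E\sum_{u\in\mathcal N_t}f(V_u(s),s\le t)=\Pi_0\big[\e^{\sqrt2B_t}f(B_s,s\le t)\big].
\end{equation}
We also use its version at first passage times and the many-to-two formula, see \cite{HR}. The transition density of $B$ killed at $0$ satisfies
\begin{equation}\label{kill}
p^0_t(a,x)=p^0_t(x,a)\le C\,ax\,t^{-3/2}\e^{-(x-a)^2/(2t)}.
\end{equation}
For $A\ge1$ let $\Omega_{A,k}:=\{V_u(t)>-A\ \forall t\le k,\ u\in\mathcal N_t\}$ and $\Omega_A:=\bigcap_k\Omega_{A,k}$. Doob's inequality for the martingale $\sum_u\e^{-\sqrt2V_u(t)}$ gives $\pp(\Omega_A^c)\le \e^{-\sqrt2A}$. Thus, to prove tightness or convergence to $0$ in probability, it is enough to bound expectations on $\Omega_A$ for each fixed $A$.

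\begin{lemma}\label{bar}
\begin{description}
\item{(i)} Locally uniformly in $\gamma>\sqrt2$, $\ \E[\hZ_k(\gamma);\Omega_{A,k}]\le CA\,\e^{(\gamma-\sqrt2)A}(k+1)^{-3/2}$.
\item{(ii)} For $k\le n$ and real $\beta$ with $|\beta-\sqrt2|\le R/\sqrt n$, $\ \E[\hZ_k(\beta);\Omega_A]\le C_{A,R}(k+1)^{-1/2}$.
\item{(iii)} Locally uniformly in $\{\sigma>1/\sqrt2,\ \re q(z)<0\}$, $\ \E[|\hZ_k(z)|;\Omega_A]\le C_A(k+1)^{-3/4}$.
\item{(iv)} For $\gamma,\varepsilon>0$ there is $c>0$ such that, for all $n$ and $a>0$,
$$\pp\Big(\max_{k\le n}\e^{-\varepsilon(n-k)}\hZ_k(\gamma)>a\Big)\le2\,\pp\big(\hZ_n(\gamma)>ca\big).$$
\end{description}
\end{lemma}

\begin{proof}
By \eqref{m21}, for real $\beta$ and $k\ge1$,
$$\E[\hZ_k(\beta);\Omega_{A,k}]\le\int_0^\infty \e^{-(\beta-\sqrt2)(x-A)}p^0_k(A,x)\,\ud x .$$
So (i) and (ii) follow from \eqref{kill}. By \eqref{hat}, the Cauchy-Schwarz inequality and (i) with $\gamma=2\sigma$, we have $\E[|\hD_j(z)|;\Omega_{A,j}]\le C_A(j+1)^{-3/4}$. Inserting this in the first identity of \eqref{hat} gives (iii).

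By \eqref{many} there is $c>0$ with $\pp(\hZ_j(\gamma)\ge2c\,\e^{-\varepsilon j})\ge3/4$ for all $j\ge0$. Let $k$ be the first time at which $\e^{-\varepsilon(n-k)}\hZ_k(\gamma)>a$. On $\{k\le n\}$ write $\hZ_n(\gamma)=\sum_{u\in\mathcal N_k}\e^{-\gamma V_u(k)}\hZ^{u}_{n-k}(\gamma)$, where the superscript refers to the subtree of $u$. Call $u$ bad if $\hZ^u_{n-k}(\gamma)<2c\,\e^{-\varepsilon(n-k)}$. By Markov's inequality, with conditional probability at least $1/2$, the bad particles carry at most half of $\hZ_k(\gamma)$. In that case $\hZ_n(\gamma)>ca$. This proves (iv).
\end{proof}

\subsection{The interior and the critical point}

\noindent\textbf{Proof of Theorem \ref{thm3}(i) and (ii):} Part (ii) follows from \eqref{F1c} and Hurwitz's theorem. For (i), let $\ell_n:=\frac3{2\sqrt2}\log n$ and $F_n(z):=\langle \e^{z\cdot},\mathcal E_n\rangle=\e^{z\ell_n}\hZ_n(z)$. The domain $\D_2^+$ is the union of $\{\sigma>\sqrt2\}$ and $\{\sigma>1/\sqrt2,\ \re q(z)<0\}$.

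Let $\sqrt2<\gamma_1<\sigma<\gamma_2$. Then $|F_n(z)|\le F_n(\gamma_1)+F_n(\gamma_2)$, which is tight by (F2). The atoms outside $[-R,R]$ contribute at most $\e^{-cR}(F_n(\gamma_1)+F_n(\gamma_2))$. The same holds for $\mathcal E$, and $\langle \e^{\gamma_j\cdot},\mathcal E\rangle<\infty$ a.s.\ by Fatou's lemma. Hence $F_n\dto\langle \e^{z\cdot},\mathcal E\rangle$ in $\mathcal H(\{\sigma>\sqrt2\})$.

Now let $U$ be a disc on which $\re q\le-\varepsilon<0$ and $\sqrt2<\gamma_1\le2\sigma\le\gamma_2$. We apply Lemma \ref{leng} to the sum in \eqref{hat}, multiplied by $\e^{z\ell_n}$. This gives
$$\Gamma\le C\sum_{j=1,2}\sum_{k<n}\e^{-2\varepsilon(n-k)}\e^{\gamma_j\ell_n}\hZ_k(\gamma_j)\le C\sum_{j=1,2}\max_{k\le n}\e^{-\varepsilon(n-k)}\e^{\gamma_j\ell_n}\hZ_k(\gamma_j).$$
The right side is tight by Lemma \ref{bar}(iv) and (F2). Also $\e^{z\ell_n+q(z)n}\to0$ on $U$. So $(F_n)$ is tight in $\mathcal H(\D_2^+)$. As $\D_2^+$ is connected, the law of a limit point is determined by its restriction to $\{\sigma>\sqrt2\}$. This proves that $F$ exists and that $F_n\dto F$. Since $F>0$ on $(\sqrt2,\infty)$, the zeros converge too.\qed

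\subsection{The half-lines and the triple points}

\noindent\textbf{Proof of Theorem \ref{thm3}(iii) and (iv):} Write $z=z_n(\zeta)$ and $w=z_n(\eta)$. In case (iii), $\re q(z_0)<0$, and we set
$$F_n(\zeta):=n^{1/4}\hZ_n(z),\qquad g_k(\zeta):=n^{1/4}\e^{q(z)(n-k)}.$$
In case (iv), $\re q(z_0)=0$ and $z_0q'(z_0)=-1$, so that $q(z)=q(z_0)-\zeta/n+O(n^{-2})$. We set
$$F_n(\zeta):=n^{-1/4}W_n(z),\qquad g_k(\zeta):=n^{-1/4}\e^{-q(z)k}.$$
In both cases $F_n=\sum_{k<n}g_k\,\hD_k\circ z_n+o(1)$ and $|\sigma-1/\sqrt2|\le C/\sqrt n$, locally uniformly in $\zeta$. Moreover, for $1/n\le\varepsilon\le1$,
\begin{equation}\label{gk}
\sum_{k<\varepsilon n}\frac{|g_k|^2}{(k+1)^{1/2}}\le C\sqrt\varepsilon,\qquad \sum_{k<n}\frac{|g_k|^2}{(k+1)^{3/4}}\to0,\qquad \sum_{k<n}\frac{|g_k|^3}{(k+1)^{3/2}}\to0 .
\end{equation}
By Lemma \ref{leng}, Lemma \ref{bar}(ii) and the first bound, $(F_n)$ is tight and the terms with $k<r_n:=\lfloor\sqrt n\rfloor$ are negligible. We check the conditions of Proposition \ref{crit}. Since $z+w\to2z_0$ and $\re q(2z_0)=-2\tau_0^2<0$, condition (b) follows from \eqref{hat}, Lemma \ref{bar}(iii) and the second bound. The $k$-th term in (c) is at most $C|g_k|^3\hZ_k(3\sigma)$, and $3\sigma\to3/\sqrt2>\sqrt2$. So (c) follows from Lemma \ref{bar}(i) and the third bound.

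The sum in (a) equals $\cv(z,\bar w)\sum_kg_k(\zeta)\overline{g_k(\eta)}\hZ_k(z+\bar w)$. By Lemma \ref{bar}(ii) and \eqref{gk}, the terms with $k<\varepsilon n$ contribute $O(\sqrt\varepsilon)$ in mean on $\Omega_A$. For $\varepsilon n\le k<n$, put
$$E_k:=\sqrt k\,\hZ_k(z+\bar w)-D\,\Psi\big(\sqrt k(z+\bar w-\sqrt2)\big).$$
By \eqref{F1c}, $\max_k\E[1\wedge|E_k|]\to0$. With $\beta:=\re(z+\bar w)$ we have $|\hZ_k(z+\bar w)|\le \e^{q(\beta)k}W_k(\beta)$ and $0\le q(\beta)n\le C$. Doob's inequality for $W_k(\beta)$ from time $\lceil\varepsilon n\rceil$, together with \eqref{F1c}, shows that $\max_k|E_k|$ is tight. The weights $|g_k(\zeta)g_k(\eta)|k^{-1/2}$ have bounded sum, and $|E_k|\le(1+\max_j|E_j|)(1\wedge|E_k|)$. So the total contribution of the $E_k$ tends to $0$ in probability. It remains to compute
$$\lim_{n\to\infty}\sum_{r_n\le k<n}\frac{g_k(\zeta)\overline{g_k(\eta)}}{\sqrt k}\,\Psi\big(\sqrt k(z+\bar w-\sqrt2)\big).$$
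In case (iii) this is $(\e^{-2\re q(z_0)}-1)^{-1}\Psi(\zeta+\bar\eta)$. In case (iv) it is $\int_0^1\e^{(\zeta+\bar\eta)s}s^{-1/2}\ud s$, because $\Psi(0)=1$. Hence (a) holds with $W$ a positive multiple of $D$.\qed

\subsection{The segments}

Fix $z_0$ on a segment with $\sigma_0>0$. Then $\re q(z_0)=0$ and $\sqrt2<2\sigma_0<2\sqrt2$. Let $z_n$ and $h_n$ be as in \eqref{zn}, and put
$$s:=\lfloor n/2\rfloor,\qquad L:=\lfloor n/h_n\rfloor,\qquad b_n:=h_n/\sigma_0 .$$
These choices give
\begin{equation}\label{scale}
c\le \e^{\sqrt2b_n}n^{-3/2}L\le C .
\end{equation}
With $z=z_n(\zeta)$, we have
\begin{equation}\label{split}
W_n(z)=W_s(z)+\e^{-q(z_0)n}\e^{\zeta}S_n(\zeta),\qquad S_n(\zeta):=\e^{h_n}\sum_{s\le k<n}\e^{q(z)(n-k)}\hD_k(z).
\end{equation}
We shall show that $W_s\circ z_n$ and $S_n$ are both asymptotically constant in $\zeta$, and bounded away from $0$ and $\infty$. The first assertion of the next lemma is known \cite{KM,HK2}. The barrier arguments below are of the kind used in \cite{AS,MP}.

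\begin{lemma}\label{head}
$W_k(z_0)$ converges a.s.\ and in $L^1$ to a limit $W_\infty(z_0)$, whose law has no atoms. If $k_n\to\infty$ and $k_n\le n/2$, then $W_{k_n}(z_n(\zeta))\to W_\infty(z_0)$ in probability, locally uniformly in $\zeta$.
\end{lemma}

\begin{proof}
The predictable quadratic variation of $W_k(z_0)$ is $\cv(z_0,\bar z_0)\Sigma$, with $\Sigma:=\sum_k\hZ_k(2\sigma_0)$. By Lemma \ref{bar}(i), $\pp(\Sigma>\e^{2\sigma_0A})\le CA\,\e^{-\sqrt2A}$. As $\sigma_0<\sqrt2$, we get $\E\sqrt\Sigma<\infty$. Burkholder's inequality then gives $\E\sup_k|W_k(z_0)|<\infty$, and convergence follows.

Let $\theta$ be the first branching time and $x$ the position at that time. Then
\begin{equation}\label{fix}
W_\infty(z)=\e^{zx-m(z)\theta}\big(W'_\infty(z)+W''_\infty(z)\big)
\end{equation}
for $z=z_0$ and for $z\in\D_1$, where $W'_\infty,W''_\infty$ are independent copies of $W_\infty$, independent of $(x,\theta)$. By Lemma \ref{atom}, $W_\infty(z_0)$ is either atomless or a.s.\ equal to its mean $1$. The latter contradicts \eqref{fix}.

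For fixed $J$, $W_J(z_n(\zeta))\to W_J(z_0)$. We apply Lemma \ref{leng} to $(W_{k_n}-W_J)\circ z_n$ on a fixed disc. By Lemma \ref{bar}(i),
$$\E[\Gamma;\Omega_A]\le C_A\sum_{J\le k\le n/2}\e^{2kh_n/n}k^{-3/2}\le C_A\big(J^{-1/2}+\e^{h_n}(n/h_n)^{-1/2}\big).$$
The last term tends to $0$ since $\sigma_0<\sqrt2$. Letting $n\to\infty$ and then $J\to\infty$ completes the proof.
\end{proof}

\begin{lemma}\label{upper}
$S_n(0)$ is tight, and $S_n(\zeta)-S_n(0)\to0$ in probability, locally uniformly in $\zeta$.
\end{lemma}

\begin{proof}
{\it Step 1.} We claim that, for $\gamma>\sqrt2$, integers $t\ge1$ and $\ell\in\R$,
\begin{equation}\label{block}
\E\Big[1\wedge\sum_{k=t}^{t+L}\e^{\gamma\ell}\hZ_k(\gamma);\ \Omega_A\Big]\le C_{A,\gamma}\,\e^{\sqrt2\ell}\,t^{-3/2}\big(L+|\ell|\sqrt L\big).
\end{equation}
Consider a particle with $V_u(t)=\ell+y$, $y>0$. We distinguish whether or not one of its descendants hits the level $\ell$ by time $t+L$. By \eqref{m21}, the contribution of its descendants to the sum, truncated at $1$, has mean at most $\e^{-\sqrt2y}f(y)$, where
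$$f(y):=\Pi_y(T\le L)+\sum_{k=0}^L\Pi_y\big[\e^{-(\gamma-\sqrt2)B_k};T>k\big].$$
For $y\le0$ we bound this mean by $1$. By the subadditivity of $1\wedge\cdot$, \eqref{m21} and \eqref{kill}, the left side of \eqref{block} is at most
$$CA\,\e^{\sqrt2\ell}t^{-3/2}\Big(A+|\ell|+\int_0^\infty(A+|\ell|+y)f(y)\,\ud y\Big).$$
Now $\int_0^\infty f\,\ud y\le C\sqrt L$ and $\int_0^\infty yf\,\ud y\le CL$. For the first term of $f$ this is Brownian scaling. For the second, use the symmetry of $p_k^0$, together with $\Pi_x(T>k)\le x/\sqrt k$ and $\Pi_x[B_k;T>k]=x$. This proves \eqref{block}.

\smallskip
\noindent{\it Step 2.} For those $j\ge1$ with $n-(j-1)L>s$, let $Y_j(\gamma)$ be the sum of $\e^{\gamma b_n}\hZ_k(\gamma)$ over $n-jL\le k<n-(j-1)L$. Apply \eqref{block} with $t=n-jL\ge n/3$ and $\ell=b_n-x$. By \eqref{scale},
$$\pp\big(Y_j(\gamma)>\e^{\gamma x},\,\Omega_A\big)\le C_{A,\gamma}(1+x)\e^{-\sqrt2x},\qquad x\ge0 .$$
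Taking $x=R+j/(2\gamma)$ and summing over $j$, we see that $\max_j\e^{-j/2}Y_j(\gamma)$ is tight.

Let $|\zeta|\le h_n/2$. Then $2\,\re q(z)\le-h_n/n\le-3/(4L)$ for large $n$, and $|\sigma-\sigma_0|b_n\to0$. Fix $\sqrt2<\gamma_1<2\sigma_0<\gamma_2$. For $S_n$ on this disc, the quantity $\Gamma$ of Lemma \ref{leng} is at most $C\sum_j\e^{-3j/4}(Y_j(\gamma_1)+Y_j(\gamma_2))$, and so is tight. Hence $\sup_{|\zeta|\le h_n/4}|S_n(\zeta)|$ is tight. Since $h_n\to\infty$, Cauchy's estimate for $S_n'$ gives the result.
\end{proof}

\begin{lemma}\label{hit}
Let $I:=[n-s-L,\,n-s-2]$. There is $c>0$ such that, for large $n$ and all $y\in[\sqrt s/2,2\sqrt s]$,
$$\pp\big(V_u(k)\le-y\mbox{ for some integer }k\in I\mbox{ and some }u\in\mathcal N_k\big)\ge c\,\e^{-\sqrt2y}L/n .$$
\end{lemma}

\begin{proof}
Let $H$ be the number of particles whose path $V_u$ reaches $-y$ for the first time at a time in $I$. By the many-to-one formula, $\E H=\e^{-\sqrt2y}\Pi_y(T\in I)$, which is of order $\e^{-\sqrt2y}L/n$. By the many-to-two formula,
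$$\E[H(H-1)]=2\e^{-\sqrt2y}\int_0^n\!\ud t\int_0^\infty p_t^0(y,x)\,\e^{-\sqrt2x}\,\Pi_x(t+T\in I)^2\,\ud x .$$
For $x\le y/2$, \eqref{kill} gives $p^0_t(y,x)\le Cx/y^2\le Cx/n$ for all $t$, and $\int\Pi_x(t+T\in I)\ud t\le L$. The range $x>y/2$ contributes at most $n\e^{-y/\sqrt2}=o(L/n)$ to the double integral. So $\E H^2\le C\E H$, and $\pp(H\ge1)\ge c\,\E H$. After the first such passage, a given line of descent lies below $-y$ at the next integer time with probability at least $\Pi_0(B_1\ge\sqrt2)$.
\end{proof}

\begin{lemma}\label{lower}
$\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}\pp(|S_n(0)|\le\varepsilon)=0$.
\end{lemma}

\begin{proof}
Write $z=z_n(0)$. There are $\delta,p>0$ such that, for large $n$,
\begin{equation}\label{nondeg}
\sup_{a\in\C}\pp(|\hZ_j(z)-a|\le\delta)\le1-p\qquad\mbox{for all }1\le j\le L .
\end{equation}
Indeed, $\e^{-1}\le|\e^{q(z)j}|\le1$ for such $j$. By Lemma \ref{head}, any sequence $W_{j_n}(z_n(0))$ with $1\le j_n\le L$ has a subsequence converging in probability to $W_j(z_0)$ for some $1\le j\le\infty$. None of these limits is constant, which proves \eqref{nondeg}.

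Fix $x>0$. Call $u\in\mathcal N_s$ good if it has a descendant $v$ with $V_v(k)\le b_n+x$ at some integer time $k\in[n-L,n-2]$. Given $\F_s$, these events are independent. If $\sqrt s\le V_u(s)\le2\sqrt s$ and $n$ is large, Lemma \ref{hit} and \eqref{scale} show that $u$ is good with conditional probability at least $c\,\e^{\sqrt2x}\sqrt n\,\e^{-\sqrt2V_u(s)}$, where $c$ does not depend on $x$. By \eqref{F1m}, these probabilities sum to at least $c\,\e^{\sqrt2x}D$ with probability tending to $1$. Let $N_{n,x}$ be the number of good particles. Since $D>0$, Chebyshev's inequality gives, for every $N$,
\begin{equation}\label{good}
\lim_{x\to\infty}\limsup_{n\to\infty}\pp(N_{n,x}<N)=0 .
\end{equation}

For each good $u$, let $k_u$ be the first time $k$ as above, and let $v_u$ be its descendant with the smallest value of $V$ at that time. Each $k_u$ is a stopping time for the family of $u$. Condition on everything except the subtrees issued from the particles $v_u$ at the times $k_u$. By the branching property, these subtrees are independent BBMs. Since $S_n(0)=\e^{h_n}(\hZ_n(z)-\e^{q(z)(n-s)}\hZ_s(z))$, conditionally $S_n(0)$ is a constant plus
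$$\sum_{u\ {\rm good}}\e^{h_n-zV_{v_u}(k_u)}\,\hZ^{v_u}_{n-k_u}(z).$$
For large $n$ every coefficient has modulus at least $\e^{-\sigma_0x}/2$. By \eqref{nondeg} and Lemma \ref{KR},
$$\pp\big(|S_n(0)|\le\delta \e^{-\sigma_0x}/2\big)\le\pp(N_{n,x}<N)+C(Np)^{-1/2}.$$
We conclude by choosing $N$ large and then using \eqref{good}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm3}(v):} Let $\zeta_n^*$ be the principal logarithm of $-W_\infty(z_0)\e^{q(z_0)n}/S_n(0)$, and $\zeta_n^*=0$ if this is undefined. By Lemmas \ref{head}, \ref{upper} and \ref{lower}, $(\zeta_n^*)$ is tight. By \eqref{split} and the same lemmas,
$$\frac{W_n(z_n(\zeta))}{W_\infty(z_0)}-\big(1-\e^{\zeta-\zeta_n^*}\big)\to0$$
in probability, locally uniformly in $\zeta$. Hurwitz's theorem, applied along subsequences on which $\zeta_n^*$ converges in law, gives the claim.\qed

\section{Zeros and singularities of the martingale limit}\label{sec6}

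\noindent\textbf{Proof of Theorem \ref{thm4}:} (i) Let $\varepsilon_n\downarrow0$, $U=\{\re\zeta>0\}$, $z_n(\zeta)=z_0\e^{-\varepsilon_n\zeta}$, $N_n=\varepsilon_n^{-1/2}$ and $t_n=\lceil\varepsilon_n^{-2}\rceil$. By \eqref{cov}, $(W_\infty-W_{t_n})(z_n(\zeta))/N_n\to0$ in $L^2$, locally uniformly, and Proposition \ref{gauss} applies with $K(\zeta,\eta)=\varrho/(\zeta+\bar\eta)$. So the zeros converge to those of $G[1/(\zeta+\bar\eta)]$.

For $\omega(\zeta):=(\zeta-1)/(\zeta+1)$ we have
$$\frac1{1-\omega(\zeta)\overline{\omega(\eta)}}=\frac{(\zeta+1)(\bar\eta+1)}{2(\zeta+\bar\eta)} .$$
Hence the limit is the preimage under $\omega$ of the zero set of $\sum_{k\ge0}g_kw^k$, with i.i.d.\ standard complex Gaussian coefficients $g_k$. By Peres and Vir\'ag \cite{PV}, this set is a.s.\ infinite and is determinantal with the Bergman kernel of the disc. Its preimage is determinantal with the Bergman kernel $\pi^{-1}(\zeta+\bar\eta)^{-2}$ of $U$.

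As the limit is a.s.\ infinite, each fixed neighbourhood of $z_0$ contains infinitely many zeros of $W_\infty$, $\pp^*$-a.s. Applying this to a countable dense set of points $z_0$ gives the last assertion.

\smallskip
\noindent(ii) The singular points form a closed set, and by (i) it contains the arcs. By symmetry, it suffices to fix a disc $U\subset\{\sigma>0\}$ centred on a segment and to show that $\pp(W_\infty\in\mathsf H)=0$. Here $\mathsf H\subset\mathcal H(\D_1)$ consists of the functions that extend analytically to $\D_1\cup U$. It is a linear subspace, stable under multiplication by entire functions, and it is Borel as a continuous injective image of $\mathcal H(\D_1\cup U)$.

Suppose $\pp(W_\infty\in\mathsf H)>0$. By \eqref{fix} and Lemma \ref{atom}, this probability is $1$. Denote the extension by $\widetilde W$. By the branching property and the identity theorem,
$$\widetilde W(z)=\sum_{u\in\mathcal N_n}\e^{-q(z)n-zV_u(n)}\,\widetilde W^u(z),\qquad z\in\D_1\cup U,$$
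where, given $\F_n$, the $\widetilde W^u$ are independent copies of $\widetilde W$. By \eqref{cov}, $\widetilde W$ is not deterministic. So there is a point $z$ in the nonempty open set $U\cap\{\re q<0\}$ at which $\widetilde W(z)$ is not a.s.\ constant. Choose $\delta,p>0$ with $\sup_a\pp(|\widetilde W(z)-a|\le\delta)\le1-p$. By \eqref{many}, the number of coefficients of modulus at least $1$ in the sum tends to infinity in probability. Lemma \ref{KR} then gives $\sup_a\pp(|\widetilde W(z)-a|\le\delta)=0$, which is impossible.\qed

\appendix
\section{Appendix}

\subsection{A concentration inequality for complex sums}

\begin{lemma}\label{KR}
Let $Y_1,\dots,Y_N$ be independent complex random variables with $\sup_a\pp(|Y_j-a|\le\delta)\le1-p$ for all $j$, and let $Y_0$ be independent of them. Then $\sup_a\pp(|\sum_{j=0}^NY_j-a|\le\delta)\le C(Np)^{-1/2}$, with an absolute constant $C$.
\end{lemma}

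\begin{proof}
For each $j\ge1$, either the real part or the imaginary part of $Y_j$ gives mass at most $1-p/2$ to every closed interval of length $\delta$. One of the two alternatives holds for at least $N/2$ indices. For real independent summands, the Kolmogorov-Rogozin inequality \cite[Chapter III]{Pe} bounds the mass that the sum gives to an interval of length $\delta$ by $C(\sum_j(1-Q_j))^{-1/2}$, where $Q_j$ is the largest such mass for the $j$-th summand. Apply it to that coordinate, conditionally on the remaining variables.
\end{proof}

\subsection{A dichotomy for atoms}

\begin{lemma}\label{atom}
Let $\mathsf E$ be $\C$ or $\mathcal H(\D_1)$, and let $\mathsf H\subset\mathsf E$ be a Borel linear subspace. Let $Y,Y',Y''$ be i.i.d.\ in $\mathsf E$, and let $M$ be an independent random element of $\mathsf E$ without zeros, such that $M\mathsf H=\mathsf H$. If $Y$ has the same law as $M(Y'+Y'')$, then $\sup_y\pp(Y\in y+\mathsf H)\in\{0,1\}$.
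\end{lemma}

\begin{proof}
Let $a(y):=\pp(Y\in y+\mathsf H)$ and suppose $a^*:=\sup a>0$. Distinct cosets are disjoint, so $a^*$ is attained, and only on finitely many cosets. If $a(y)=a^*$, then $a^*=\E\,a(y/M-Y')$. Hence $a(y'-Y')=a^*$ a.s.\ for some $y'$. So $Y$ is carried by finitely many cosets, and we let $N$ be the number of those with positive mass. Since $\mathsf E/\mathsf H$ is a real vector space, $Y'+Y''$ charges at least $2N-1$ cosets. For almost every value of $M$, multiplication by $M$ maps these injectively into the $N$ cosets charged by $Y$. Thus $2N-1\le N$, that is, $N=1$.
\end{proof}

\end{document}
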